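# Localization at all energies for the Anderson Hamiltonian with two-dimensional white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalised Schrödinger operator with white noise potential on $\mathbb R^2$ almost surely has an orthonormal basis of exponentially decaying eigenfunctions, and that exponential dynamical localization holds on every compact energy interval. There is no restriction on the energy or on the strength of the noise.

## 1 Introduction

This paper concerns the random Schrödinger operator
$$\mathcal H=-\Delta+\xi\quad\text{on }L^2(\mathbb R^2),\tag{1.1}$$
where $\xi$ is white noise. It is known as the *Anderson Hamiltonian*, after [An]. As $\xi$ is not a function, (1.1) is defined as a renormalised limit. Once it is defined, the basic question is whether it traps a quantum particle. The scaling theory of [AALR] predicts that in two dimensions it does so at every energy. We prove this prediction for (1.1).

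Sections 1.1 and 1.2 review earlier work, and Section 1.3 describes the origin of our techniques. The results are stated in Section 1.4 and the ideas behind them in Section 1.5. Sections 1.6 and 1.7 contain the outline and the notation.

### 1.1 Construction of the operator and its spectrum

Allez and Chouk [AC] constructed (1.1) on the torus. Labbé [La] and Gubinelli, Ugurcan and Zachhuber [GUZ] treated boxes and tori in dimensions up to three. Matsuda and van Zuijlen [MZ] covered general subcritical potentials on bounded domains, and constructed the integrated density of states. The operator on the plane was studied by Ugurcan [Ug], Ueki [Ue], and Hsu and Labbé [HsL]. Its spectrum is almost surely $\mathbb R$ [Ue, HsL]. The asymptotics of the lowest eigenvalues in large boxes and the Lifschitz tails are also known [CZ, Ma, MZ].

These works do not determine the spectral type. We determine it on the whole real line.

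### 1.2 Localization

In one dimension, localization at all energies goes back to [GMP]; for white noise see Dumaz and Labbé [DL]. In higher dimensions, multiscale analysis [FS] and the fractional moment method [AM, AENSS] apply at strong disorder or near the edge of the spectrum. For example, Fischer, Leschke and Müller [FLM] treated regular Gaussian potentials at low energies.

A recent preprint of OpenAI [O] obtains pure point spectrum at every disorder for the Anderson model on $\mathbb Z^2$ with uniformly distributed potential. It is the closest work to ours. It asserts neither exponential decay nor dynamical localization.

To our knowledge, localization at all energies was not known for any operator $-\Delta+V$ on $\mathbb R^2$ whose potential is stationary with a finite range of dependence.

### 1.3 Techniques

*Ideas taken from earlier work.* We use no result of [O], but we owe the strategy to it. The following ideas come from there:

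- the Dirichlet form built from a scattering matrix, and its favourable behaviour under rank-one changes;
- a hierarchy of rare resonant cells;
- the combination of a first variation, logarithmic capacity and the submean inequality, which makes the conductivity vanish;
- a final bootstrap with absorbing barriers.

Locally we use the exponential transformation, as in [HaL, MZ]. Spectral averaging is classical [SW], and our last step follows Graf [Gr].

*Techniques for the continuum.* No perturbation of the potential in (1.1) has rank one, and a cell interacts with its exterior through infinitely many channels. In [O] absorbing sites are closed one at a time using truncated Cauchy variables. We instead lower an everywhere positive absorption continuously and integrate by parts in the noise. The absorption is weighted by Cameron–Martin densities, which concentrates it where the noise happens to form a resonator. Every error is then bounded by a small fraction of the energy already present.

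### 1.4 Main results

Let $\mathcal H$ be the self-adjoint operator of [HsL, Theorem 1], recalled in Section 2.1. We write $1_z$ for the indicator of the unit square centred at $z\in\mathbb Z^2$, and $\|\cdot\|_1$ for the trace norm.

**Theorem 1.1.** *For every compact interval $\mathbb I\subset\mathbb R$ there are $C,c>0$ such that for all $z,z'\in\mathbb Z^2$*
$$\mathbb E\Big[\sup_{|\phi|\le 1_{\mathbb I}}\|1_z\,\phi(\mathcal H)\,1_{z'}\|_1\Big]\le Ce^{-c|z-z'|},$$
*the supremum being over Borel functions.*

The choice $\phi(E)=e^{-itE}1_{\mathbb I}(E)$ gives dynamical localization, uniformly in time.

**Corollary 1.2.** *Almost surely, $L^2(\mathbb R^2)$ has an orthonormal basis of eigenfunctions $\psi$ of $\mathcal H$, for each of which $\|1_z\psi\|$ decays exponentially in $|z|$. The eigenvalues are dense in $\mathbb R$.*

*Proof.* Almost surely, for each $\mathbb I=[-n,n]$, the supremum in Theorem 1.1 is at most $C_\omega(1+|z'|)^3e^{-c|z-z'|/2}$ for all $z,z'$. Hence the orbits $e^{-it\mathcal H}1_{\mathbb I}(\mathcal H)1_{z'}g$ are uniformly tight in space. The resolvent is locally compact (Lemma 2.7), so the RAGE theorem puts these vectors in the pure point subspace. Their span is dense.

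The vectors $1_{\{E\}}(\mathcal H)1_{z'}g$ decay exponentially and span a dense subspace of the eigenspace of $E$. The Gram–Schmidt procedure gives the basis. Finally, the spectrum is $\mathbb R$ by [HsL, Theorem 2]. ∎

**Remark 1.3.** By scaling, $-\Delta+\beta\xi$ is unitarily equivalent in law to $\beta^2(\mathcal H+\mathrm{const})$. Both results therefore hold for every $\beta\ne0$. The proof gives no explicit lower bound on $c$.

### 1.5 Ideas behind the proof

Fix an energy $E$ and add an absorption $-iW$ to $\mathcal H-E$. The probabilities of transmission between unit squares form an electrical network on $\mathbb Z^2$, with Dirichlet form $Q$. We want to send $W$ to zero while keeping $Q$ under control.

On a very small square, all solutions of the equation are nearly proportional. This makes $Q$ nearly superharmonic as a function of the complex potential on that square. Consequently, lowering $W$ there can increase $\mathbb EQ$ essentially only through waves that are *not* at resonance.

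Inside a well surrounded by a high barrier, such waves are negligible. Yet the mean intensity in the well is not negligible, because the well is occasionally resonant. We therefore place most of the absorption in such wells. This yields absorptions $W_t\downarrow0$ along which $\mathbb EQ$ is almost decreasing.

The conductivity $d(t)$ then has a limit. Near this limit, affine functions are almost harmonic, even after large holes have been cut in the absorption. In two dimensions an annular hole has small capacity, and this forces the limit to be zero. A small conductivity starts a quadratic recursion which gives exponential decay.

### 1.6 Outline

Section 2 collects estimates for solutions and Green's functions. Section 3 contains the deterministic analysis of $Q$ and of a resonator. In Section 4 we define $W_t$ and prove that $\mathbb EQ$ is almost decreasing. In Section 5 we show that $d(t)\to0$, and in Section 6 we prove Theorem 1.1.

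### 1.7 Notation

We call $\square_z=z+[-\frac12,\frac12)^2$ a *tile*, and regard functions on $\mathbb Z^2$ as constant on tiles. The open disc is $B(x,r)$. We write $\|\cdot\|_X$ for the norm of $L^2(X)$ and $\langle f,g\rangle=\int fg$. For operators, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ the Hilbert–Schmidt norm and $A^\top$ the transpose.

The energy $E$ lies in a fixed compact interval. The constants $C,c$, and those in $\lesssim$, depend only on that interval unless stated otherwise.

## 2 Solutions and Green's functions

### 2.1 Local solutions

Let $\xi_\varepsilon$ be the convolution of $\xi$ with an even, compactly supported mollifier. Let $\mathcal K$ be compactly supported, smooth away from $0$, and equal to $(2\pi)^{-1}\log|x|$ near $0$. Set
$$Y_\varepsilon=\mathcal K*\xi_\varepsilon,\qquad c_\varepsilon=\mathbb E|\nabla Y_\varepsilon(0)|^2,\qquad Z_\varepsilon=\xi_\varepsilon+c_\varepsilon-\Delta Y_\varepsilon-|\nabla Y_\varepsilon|^2 .$$
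We use two known facts.

- $(Y_\varepsilon,Z_\varepsilon)\to(Y,Z)$ locally in $\mathcal C^{1/2}\times\mathcal C^{-1/4}$, in every $L^p(\mathbb P)$ [HaL, Section 1].
- $-\Delta+\xi_\varepsilon+c_\varepsilon$ converges in probability, in the strong resolvent sense, to a self-adjoint operator $\mathcal H$ [HsL, Theorem 1].

The distribution $e^{2Y}Z\in\mathcal C^{-1/4}_{\rm loc}$ is locally the divergence of a bounded vector field. Hence the following makes sense.

**Definition 2.1.** Let $U$ be open and $g\in L^2_{\rm loc}(U)$. We say that $\mathcal H\psi=g$ *in* $U$ if $v=e^{-Y}\psi\in H^1_{\rm loc}(U)$ and, for all compactly supported $w\in H^1(U)$,
$$\int e^{2Y}\nabla v\cdot\nabla w+\langle e^{2Y}Z,vw\rangle=\int e^Ygw .$$

**Lemma 2.2.** *Almost surely, the following hold.*

*(a) Elements of the domain of $\mathcal H$ are solutions in this sense.*

*(b) Adding a bounded, compactly supported $h$ to $\xi$ replaces $\mathcal H$ by $\mathcal H+h$, both as an operator and in Definition 2.1.*

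*(c) Two white noises that agree on $U$ have the same solutions in $U$.*

*Proof.* For (a), apply the regularised resolvents at $i$ to $(\mathcal H-i)\psi$. By Caccioppoli's inequality the corresponding $v_\varepsilon$ are bounded in $H^1_{\rm loc}$ along a subsequence, so the equation passes to the limit.

The operator statement in (b) holds because the mollifications of $h$ converge strongly as multiplication operators. For the other statements, the two fields $Y_\varepsilon$ differ by a function that converges locally in $C^1$, on $\mathbb R^2$ or on $U$. Multiplication by its exponential preserves $H^1_{\rm loc}$ and intertwines the regularised forms, hence also their limits. ∎

**Definition 2.3.** A point $x$ is *$\ell$-tame* if $(\mathcal H-E)\varphi=0$ has a solution $\varphi:B(x,10\ell)\to[\frac12,2]$.

By Lemma 2.2(c), this event is determined by the noise in $B(x,10\ell)$.

**Lemma 2.4.** *For $\ell\le1$, the probability that a given tile contains a point that is not $\ell$-tame is at most $C\exp(-c\ell^{-1/2})$.*

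*Proof.* The norm of $(Y,Z)$ near the tile has exponential tails, by the equivalence of moments in the first two Wiener chaoses. Suppose that it is at most $c\ell^{-1/2}$, with $c$ and $\ell$ small. After rescaling $B(x,10\ell)$ to $B(0,10)$ and dividing by $e^{2Y(x)}$, the equation becomes
$$\int a\nabla v\cdot\nabla w=\int\mathbf b\cdot\nabla(vw),\qquad\|a-1\|_\infty+\|\mathbf b\|_\infty\lesssim c .$$
This problem is coercive. By [GT, Theorem 8.15], its solution with boundary value $1$ satisfies $|v-1|\lesssim c$. ∎

**Lemma 2.5.** *Write $[\psi]_X=\|\psi\|_X+\ell^2\|(\mathcal H-E)\psi\|_X$.*

*(a) If $x$ is $\ell$-tame and $(\mathcal H-E)\psi=g$ in $B(x,2\ell)$, then $u=\psi/\varphi$ solves $-\operatorname{div}(\varphi^2\nabla u)=\varphi g$, and*
$$\|u\|_{L^\infty(B(x,\ell))}+\|\nabla u\|_{B(x,\ell)}\lesssim\ell^{-1}[\psi]_{B(x,2\ell)} .\tag{2.1}$$

*(b) Let $\chi:\mathbb R^2\to[0,1]$ be Lipschitz. Suppose that $\operatorname{supp}\nabla\chi$ is compact and consists of $\ell$-tame points, and let $X$ be its $2\ell$-neighbourhood. If $\psi,\psi',\mathcal H\psi,\mathcal H\psi'$ are square integrable on the $2\ell$-neighbourhood of $\operatorname{supp}\chi$, then*
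$$\Big|\int\chi\,(\psi\,\mathcal H\psi'-\psi'\mathcal H\psi)\Big|\lesssim\ell^{-1}\|\nabla\chi\|_\infty[\psi]_X[\psi']_X .\tag{2.2}$$

*Proof.* Solutions are locally bounded [GT, Theorem 8.17], so the usual ground state substitution is valid. Then (2.1) is local boundedness together with Caccioppoli's inequality.

If $\chi$ has compact support, the integral in (2.2) equals $\int\nabla\chi\cdot j$, where
$$j=e^{2Y}(v\nabla v'-v'\nabla v)=\varphi^2(u\nabla u'-u'\nabla u).$$
Cover $\operatorname{supp}\nabla\chi$ by discs of radius $\ell$ with bounded overlap and use (2.1). In general, multiply $\chi$ by a cutoff at radius $n$ with slope $1/n$. By Lemma 2.4 all points of $B(0,3n)$ are $n^{-1/2}$-tame for large $n$, so the additional term tends to zero. ∎

**Lemma 2.6.** *There is $\ell_0>0$ with the following property. Let $X$ have diameter at most $R$, let $100\le w\le R$ and $\ell\le\ell_0$. Outside an event of probability $CR^2\exp(-cw\ell^{-1/2})$, there is a function $\chi$ as in Lemma 2.5(b) which equals $1$ on $X$, vanishes at distance $\ge w$ from $X$, and satisfies $|\nabla\chi|\lesssim1/w$.*

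*Proof.* Call $z\in\mathbb Z^2$ good if all points of $B(z,3)$ are $\ell$-tame. These events have a finite range of dependence. Consider self-avoiding paths of $\lfloor w/4\rfloor$ steps, diagonal steps allowed, starting at a tile that meets $X$. There are at most $CR^28^w$ of them. For each, half of the sites are bad with probability at most $2^w\exp(-cw\ell^{-1/2})$.

Off the union of these events, every curve from $X$ to distance $w$ has length at least $c'w$ within distance $2$ of the good sites. Let $\delta(x)$ be the infimum of this length over curves from $X$ to $x$, and take $\chi=(1-\delta/(c'w))_+$. ∎

### 2.2 Green's functions

Let $V$ be a bounded complex function with *absorption* $W=\operatorname{Im}V\ge0$, and let $G=(\mathcal H-E-V)^{-1}$. This inverse exists if $\inf W>0$. One has
$$G^\top=G,\qquad\operatorname{Im}G=G^*WG=GWG^*,\qquad\|W^{1/2}GW^{1/2}\|\le1 .\tag{2.3}$$
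If $P\ge0$, $\eta\ge0$ and $G'$ belongs to $V+i\eta P$, then
$$G'P^{1/2}=GP^{1/2}\big(1-i\eta P^{1/2}GP^{1/2}\big)^{-1},\quad\text{and the last factor is a contraction.}\tag{2.4}$$

**Lemma 2.7.** *Suppose that $|V|\le5$ and $W\ge w$ on $B(z,n)$, where $n\ge2$ and $0<w\le1$. Let $\ell\le\frac18$ be the largest dyadic number for which all points of $B(z,n)$ are $\ell$-tame. Then*
$$\|1_zGW^{1/2}\|_2\lesssim\ell^{-1}w^{-1/2},\qquad\|1_zG1_{B(z,n)^c}W^{1/2}\|_2\lesssim\ell^{-1}w^{-1/2}e^{-cw\ell n}.$$
*For all $p$ and $k$, the last bound has $L^p(\mathbb P)$-norm at most $C_{p,k}w^{-k-2}n^{-k}$.*

*Proof.* Let $\psi=GW^{1/2}b$ with $\|b\|=1$. By (2.3), $\|\psi\|_{B(z,n)}\le w^{-1/2}$. Then (2.1) bounds $\sup_{\square_z}|\psi|$, and hence the first Hilbert–Schmidt norm.

If $b$ vanishes on $B(z,n)$, then (2.2) for $\psi$ and $\bar\psi$ gives
$$w\|\psi\|^2_{B(z,j)}\lesssim\ell^{-1}\|\psi\|^2_{B(z,j+2)\setminus B(z,j)},\qquad j\le n-2 .$$
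Iteration proves the second bound. The last claim follows from Lemma 2.4. ∎

**Lemma 2.8.** *Let $\chi$ be as in Lemma 2.5(b), and let $X$ contain the $2\ell$-neighbourhood of $\operatorname{supp}\nabla\chi$. Suppose that $|V|\le5$ on $X$. Let $b$ and $b'$ be supported in $\{\chi=1\}\setminus X$ and $\{\chi=0\}\setminus X$, respectively.*

*(a) One has $|\langle b',Gb\rangle|\lesssim\ell^{-1}\|\nabla\chi\|_\infty\|Gb\|_X\|Gb'\|_X$.*

*(b) Suppose that $W\ge\tau>0$ on $X$. Let $G'$ belong to a noise and a potential that agree with those of $G$ on the $2\ell$-neighbourhood of $\operatorname{supp}\chi$. Then*
$$\|Gb\|_X\lesssim\big(1+(\ell\tau)^{-1}\|\nabla\chi\|_\infty\big)\|G'b\|_X .$$

*Proof.* For (a), apply (2.2) to $Gb$ and $Gb'$. For (b), apply it to $Gg$ and $G'b$, where $g\in L^2(X)$. The integral is then $\langle g,Gb\rangle-\langle g,\chi G'b\rangle$, and $\|Gg\|_X\le\|g\|/\tau$. ∎

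### 2.3 Spectral averaging

**Lemma 2.9.** *Let $U$ be bounded and open. Let $W\ge0$ be bounded away from zero outside $U$, and set $G_\zeta=(\mathcal H-E-V-\zeta1_U)^{-1}$. Then $G_s$ exists for all real $s$ outside a discrete set, and the following hold.*

*(a) $\int_{\mathbb R}\|W^{1/2}G_sb\|^2\,ds\le\pi\|b\|^2$ for $b\in L^2(U)$.*

*(b) Let $\operatorname{Im}\zeta>0$ and let $A_1,A_2$ be bounded operators. There is a function $\Xi$ with $|\{s:\Xi(s)>\Lambda\}|\lesssim1/\Lambda$ for all $\Lambda>0$, such that*
$$\|A_1(G_s-G_\zeta)A_2\|_2\le\big(|s-\zeta|+|s-\zeta|^2\Xi(s)\big)\|A_1G_\zeta1_U\|_2\|1_UG_\zeta A_2\|_2 .$$

*Proof.* Existence follows from the analytic Fredholm theorem. The Herglotz function $\langle\bar b,G_\zeta b\rangle$ is bounded by $\|b\|^2/\operatorname{Im}\zeta$, which with (2.3) gives (a). For (b), write
$$G_s=G_\zeta+(s-\zeta)G_\zeta1_UG_\zeta+(s-\zeta)^2G_\zeta1_UG_s1_UG_\zeta .$$
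By locality and symmetry, $1_UG_\zeta1_U$ is injective with dense range on $L^2(U)$. It therefore equals $(A-\zeta)^{-1}$ with $-A$ maximally dissipative. Now [AENSS, Lemma 3.1] states that
$$\big|\{s:\|M_1(A-s-i0)^{-1}M_2\|_2>\Lambda\}\big|\le C\|M_1\|_2\|M_2\|_2/\Lambda$$
with a universal constant, and (b) follows. ∎

From now on $\xi=\sum_{n\ge0}\xi_n$, with independent white noises $\xi_n$ of variance $2^{-n-1}$. For a bounded, compactly supported $P\neq0$, write $\xi_0=\xi_0^\perp-sP$, where $s$ is an independent centred Gaussian of variance $(2\int P^2)^{-1}$. Given everything except $s$, one has $\mathcal H=\mathcal H^\perp-sP$. Integration in $s$ is called *averaging along $P$*, and $p$ denotes the density of $s$.

**Lemma 2.10.** *If $V=iW$ is independent of $\xi_0$, with $W\le3$ and $\inf W>0$, then $\mathbb E\|W^{1/2}G1_z\|_2^2\lesssim1$.*

*Proof.* Average along $1_U$, where $U=B(z,2)$. For $|\zeta|\le2$ with $\operatorname{Im}\zeta>0$, the resolvent identity and Lemma 2.9(a) give
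$$\int p(s)\|W^{1/2}(G_s-G_\zeta)b\|^2ds\lesssim\|G_\zeta b\|_U^2 .\tag{2.5}$$
Take $\zeta=s'+i$ and sum over a basis of $L^2(\square_z)$. Then integrate over $|s'|\le1$ against $p$, and use Lemma 2.7 with $w=1$. ∎

## 3 Deterministic analysis

### 3.1 The Dirichlet form of a scattering matrix

**Definition 3.1.** Let $\inf W>0$. The *scattering matrix* $S=1+2iW^{1/2}GW^{1/2}$ is symmetric and unitary by (2.3). For finitely supported $f,g:\mathbb Z^2\to\mathbb R$ we set
$$k(z,z')=\|1_z(S-1)1_{z'}\|_2^2,\qquad Q(f,g)=\tfrac12\sum_{z,z'}k(z,z')\big(f(z)-f(z')\big)\big(g(z)-g(z')\big).$$
Thus $Q(f):=Q(f,f)=\frac12\|[f,S]\|_2^2$. We write $\mathcal D(f)$ for the sum of $|f(z)-f(z')|^2$ over the edges of $\mathbb Z^2$. For vector-valued functions, $Q$ and $\mathcal D$ are summed over the components.

A finite family $\mathcal F$ of such functions is *dominated* by a finitely supported $\mathbf f:\mathbb Z^2\to\mathbb R^m$ if $|f(z)-f(z')|\le|\mathbf f(z)-\mathbf f(z')|$ for all $f\in\mathcal F$ and all $z,z'$. For $\gamma>0$ we use the smooth minimum
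$$\Psi=-\gamma^{-1}\log\sum_{f\in\mathcal F}e^{-\gamma Q(f)} .$$

**Lemma 3.2.** *Let $0\le P\le1_z$, and let $W\ge w>0$ on $\square_z$. Let $G_\zeta$ and $\Psi(\zeta)$ belong to $V=iW+\zeta P$, where $\zeta=s+i\eta$ and $\eta\geq0$. Set*
$$\Gamma_\zeta=|\mathbf f-\mathbf f(z)|\,W^{1/2}G_\zeta P^{1/2},\qquad I(\zeta)=\|\Gamma_\zeta\|_2^2 ,$$
*and let $I^\perp(s)$ be the squared Hilbert–Schmidt distance from $\Gamma_s$ to the operators of rank one. For every Gaussian density $p$ and $0<\kappa<1$,*
$$-\int p\,\partial_\eta\Psi(s)\,ds\lesssim\int(p+|p'|)\big(\kappa I(s)+I(s+i\kappa)\big)ds+\log(1+\tfrac1w)\int p\sqrt{I(s)I^\perp(s)}\,ds .$$

*Proof.* Fix $f\in\mathcal F$ and put
$$F=f-f(z),\qquad A_\zeta=W^{1/2}G_\zeta P^{1/2},\qquad S_\zeta=1+2iW^{1/2}G_\zeta W^{1/2}.$$
Then $S_\zeta$ is a symmetric contraction, $1-S_\zeta S_\zeta^*=4\eta A_\zeta A_\zeta^*$ and $\partial_\zeta S_\zeta=2iA_\zeta A_\zeta^\top$.

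As $FP=0$, the energy of $f$ is $Q_\zeta=\frac12\|[F,S_\zeta]\|_2^2+4\eta\|FA_\zeta\|_2^2$. Expand the commutator in the trace class operator $\delta=S_\zeta-S_0$. The terms containing $F^2$ cancel the second summand, which leaves
$$Q_\zeta=Q_0-2\operatorname{Re}\operatorname{tr}(F\delta FS_0^*)-\operatorname{tr}(F\delta F\delta^*).$$
Since $\delta$ is analytic in $\zeta$, we get $\partial_\zeta Q_\zeta=-2i\operatorname{tr}(FA_\zeta A_\zeta^\top FS_\zeta^*)$. Hence
$$|\nabla Q_\zeta|\le4I(\zeta),\qquad\Delta Q_\zeta=-16\operatorname{tr}(N\bar N),\qquad\text{where }N=A_\zeta^*FA_\zeta .$$

The best rank-one approximation of the Hermitian operator $N$ has the form $N_1=\pm aa^*$. It satisfies $\operatorname{tr}(N_1\bar N_1)=|a^\top a|^2\ge0$. Therefore
$$-\operatorname{tr}(N\bar N)\le3\|N\|_2\|N-N_1\|_2 .$$
By (2.4), $\Gamma_\zeta$ is $\Gamma_s$ times a contraction. By (2.3), $\|A_\zeta\|^2\le(\eta+w)^{-1}$. It follows that
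$$\Delta Q_\zeta\le48(\eta+w)^{-1}\sqrt{I(s)I^\perp(s)} .$$

The smooth minimum is concave, and its partial derivatives form a probability vector. So the bounds on $\nabla Q_\zeta$ and $\Delta Q_\zeta$ also hold for $\Psi$. With $\theta=p(s)(1-\eta)_+$, Green's formula in the upper half-plane reads
$$-\int p\,\partial_\eta\Psi\,ds=\iint\nabla\theta\cdot\nabla\Psi+\iint\theta\,\Delta\Psi .$$
Finally, $I(s+i\eta)$ decreases in $\eta$ by (2.4). Split the first double integral at $\eta=\kappa$ to conclude. ∎

### 3.2 A resonator

**Assumption (for this section).** The parameter $\lambda$ is large, $L_k=\exp(\lambda^k)$ and $B_j=B(0,j)$. The operator $\mathcal L$ is $\rho^2(\mathcal H-E-V)$ written in the coordinates $(x-y)/\rho$, where $y$ is $\rho$-tame and $V=0$ on $B(y,10\rho)$. Thus on $B_{10}$
$$\mathcal L(\varphi u)=-\varphi^{-1}\operatorname{div}(\varphi^2\nabla u),\qquad\tfrac12\le\varphi\le2 .$$
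We use the maximum principle, Harnack's inequality and Hölder continuity for this equation [GT, Chapter 8]. Every fixed power of $L_k$ is $o(L_{k+1})$.

**Definition 3.3.** A *design* is a potential
$$D=\lambda^{22}1_{B_3\setminus B_2}-v1_{B_1}+e .$$
Here $v\in[0,\lambda]$, and either $e=0$ or $e=L_7^{-1}1_q$, with $q\subset B_7\setminus B_5$ a square of the grid $L_7^{-1}\mathbb Z^2$. We let $\nu$ be the law of $D$ when $v$ and $e$ are independent and uniform.

The first term is the *barrier*. Suppose that $\varphi u$ solves the homogeneous equation there, possibly with an additional complex potential bounded by $1$. Testing with an exponential weight gives the Agmon estimate
$$\|u\|_{H^1(\{2.3<|x|<2.7\})}\lesssim e^{-c\lambda^{11}}\|u\|_{B_3\setminus B_2}.\tag{3.1}$$

**Lemma 3.4.** *Let $|V'|\le1$, let $G=(\mathcal L+D+V')^{-1}$, and let $(\mathcal L+D+V')\psi=0$ in $B_3$. Then*
$$\|\psi\|_{B_2}\lesssim e^{-c\lambda^{11}}\|1_{B_3}G1_{B_3}\|\,\|\psi\|_{B_3}.$$

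*Proof.* For $g\in L^2(B_2)$, use the identity in the proof of Lemma 2.5(b) for $\psi$ and $Gg$, with $\nabla\chi$ supported in the middle of the barrier. Then apply (3.1). ∎

**Lemma 3.5.** *Let $\operatorname{div}(\varphi^2\nabla u)=0$ in the unit disc, with $\frac12\le\varphi\le2$ and $|u|\le1$. For $r\le\frac14$,*
$$\sup_{B_{1/2}}|u|\lesssim\Big(\sup_{B_r}|u|\Big)^{c/\log(1/r)} .$$

*Proof.* We may take $u$ real. Then $u$ is a harmonic function composed with a quasiconformal self-map of the disc, of bounded distortion, which fixes $0$ [AIM, Chapter 16]. By Mori's theorem, this map and its inverse are uniformly Hölder continuous. The claim follows from the logarithmic convexity of the $L^2$-means of a harmonic function on circles. ∎

The next result says that a wave which is present near the origin is caught by a random resonator, whatever the exterior is. The loss $L_8$ is much smaller than the opacity of the barrier.

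**Proposition 3.6.** *Let $X\supset B_{10}$ and $\Lambda=L_3^3$. Suppose that $G=\mathcal L^{-1}$ and $G_1=(\mathcal L+\lambda^{22}1_{B_3\setminus B_2})^{-1}$ exist, and that their compressions to $X$ have norm at most $\Lambda$. Let $\mathfrak D$ be the set of designs for which $G_D=(\mathcal L+D)^{-1}$ exists and $\|1_XG_D1_X\|\le L_{12}$. Then for all $b$ vanishing on $X$,*
$$\|Gb\|_{B_1}^2\le\Lambda^{-2}\|Gb\|_X^2+L_8\int_{\mathfrak D}\|G_Db\|_{B_1}^2\,\nu(dD).$$

*Proof.* *Step 1: the transparency of the barrier.* Let $G^{\rm D}$ be the Green's function of $\mathcal L+\lambda^{22}1_{B_3\setminus B_2}$ on $B_9$ with Dirichlet boundary conditions. It is positive. By Harnack's inequality in each variable, there is $\epsilon>0$ such that
$$G^{\rm D}(x,x')\asymp\epsilon\qquad\text{for }x\in B_8\setminus B_4,\ x'\in B_1 .$$
The largest eigenvalue $\mu$ of $1_{B_1}G^{\rm D}1_{B_1}$ satisfies $\mu\asymp1$, by comparison with the Dirichlet problems without barrier on $B_2$ and $B_9$. Its normalised eigenfunction $u_0$ is positive and bounded by a constant. Hence $\int u_0\asymp1$, and $G^{\rm D}u_0\asymp\epsilon$ on $B_8\setminus B_4$. Moreover,
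$$e^{-C\lambda^{11}}\le\epsilon\le e^{-c\lambda^{11}}.$$
The lower bound follows from a Harnack chain of discs of radius $\lambda^{-11}$. The upper bound follows from (3.1) and the maximum principle.

Let $A=B_7\setminus B_5$, and let $\chi$ equal $1$ on $B_{5.5}$ and $0$ outside $B_{6.5}$. For $g\in L^2(B_1)$ and $g'\in L^2(X)$, estimate (2.2) for $G^{\rm D}g$ and $G_1g'$ gives
$$|\langle g',G_1g-\chi G^{\rm D}g\rangle|\lesssim\epsilon\|g\|\big(\|G_1g'\|_A+\|g'\|_A\big).$$
Taking first $g'\in L^2(X\setminus B_4)$ and then $g'\in L^2(B_1)$, we obtain
$$\|1_{X\setminus B_4}G_11_{B_1}\|\lesssim\epsilon\Lambda,\qquad\|1_{B_1}(G_1-G^{\rm D})1_{B_1}\|\lesssim\epsilon^2\Lambda .\tag{3.2}$$
By the Neumann series, (3.2) also holds for $G_e=(G_1^{-1}+e)^{-1}$, and $\|1_XG_e1_X\|\le2\Lambda$.

Let $\theta=G_1u_0$. Estimate (2.2) for $\theta$ and $G^{\rm D}g'$, with $g'\in L^2(A)$, gives $\|G^{\rm D}u_0\|_A\lesssim\|\theta\|_A$. Thus
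$$\|\theta\|_A\gtrsim\epsilon,\qquad\|\theta\|_{X\setminus B_4}\lesssim\epsilon\Lambda .\tag{3.3}$$

*Step 2: coupling the wave to the well.* Let $\psi=Gb$ and $\psi_1=G_1b$. We may assume that $\|\psi\|_X<\Lambda\|\psi\|_{B_1}$. The resolvent identity gives
$$\|\psi\|_{B_1}\le\Lambda^2\|\psi_1\|_{B_3},\qquad\|\psi_1\|_X\le\Lambda^2\|\psi\|_X .$$
By the maximum principle there is $x_0\in\partial B_6$ such that $a=|\psi_1(x_0)|\gtrsim\|\psi_1\|_{B_3}$. Hence
$$\|\psi\|_{B_1}\lesssim\Lambda^2a,\qquad\|\psi_1\|_X\lesssim\Lambda^5a .$$

By Hölder continuity, $\psi_1/\varphi$ varies by at most one per cent of its value on $B(x_0,\Lambda^{-C})$. Starting from (3.3), apply Lemma 3.5 to $\theta/\varphi$ along a chain of boundedly many discs, and then once at $x_0$. We find a point of $B(x_0,\frac12\Lambda^{-C})$ at which $|\theta|\ge\epsilon\exp(-C'\lambda^6)$. On a grid square $q$ containing that point, $\theta/\varphi$ also varies by at most one per cent. Therefore
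$$\Big|\int_q\theta\psi_1\Big|\gtrsim\|\theta\|_q\|\psi_1\|_q\gtrsim L_7^{-2}e^{-C'\lambda^6}\epsilon a .$$
For $e=L_7^{-1}1_q$ one has
$$\langle u_0,G_eb\rangle-\langle u_0,G_1b\rangle=-\langle\theta,e\psi_1\rangle+\langle\theta,eG_ee\psi_1\rangle ,$$
and the last term is smaller than the preceding one by a factor $O(\Lambda/L_7)$. So either for this $e$ or for $e=0$,
$$|\langle u_0,G_eb\rangle|\ge L_7^{-4}\epsilon a .\tag{3.4}$$

*Step 3: resonance.* Fix such an $e$ and put $g_e=1_{B_1}G_e1_{B_1}$. Let $\delta=C\epsilon^2\Lambda$ with $C$ large, and let $v$ satisfy $1-v\mu\in[\delta,2\delta]$. By (3.2), $\operatorname{Re}(1-vg_e)\ge\delta/2$. Hence $G_D$ exists and $\|1_XG_D1_X\|\lesssim\Lambda^2/\delta$, so that $D\in\mathfrak D$.

On $B_1$ one has $(1-vg_e)G_Db=G_eb$. Pairing with $u_0$ and using (3.2) again gives
$$|\langle u_0,G_eb\rangle|\lesssim\delta\|G_Db\|_{B_1}.$$
These designs have $\nu$-measure at least $c\delta/(\lambda L_7^2)$. By (3.4), the integral in the statement is at least $cL_7^{-10}a^2/(\lambda\Lambda)$. This exceeds $L_8^{-1}\|\psi\|_{B_1}^2$. ∎

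## 4 Removing the absorption

### 4.1 Definition of the absorption

For $n\ge1$ let $\lambda_n=2^{100^n}$, so that $\lambda_{n+1}=\lambda_n^{100}$. At level $n$ we write $\lambda=\lambda_n$, $L_k=\exp(\lambda^k)$ and $\rho=\lambda^{-22}$.

For $y\in\rho\mathbb Z^2$, let $\nu_y$ be the image of $\nu$ under $D\mapsto\rho^{-2}D((\cdot-y)/\rho)$. These rescaled designs satisfy $|D|\le\lambda^{66}$ and $\int D^2\lesssim\lambda^{88}$. The Cameron–Martin density of the shift $\xi_n\mapsto\xi_n+D$ and its truncation are
$$M_D=\exp\Big(2^{n+1}\langle\xi_n,D\rangle-2^n\!\int D^2\Big),\qquad\widehat M_D=M_D1_{\{M_D\le L_{90}\}} .$$

Let $\vartheta$ be the radial function that vanishes for $|x|>13\rho$ and whose logarithm is piecewise linear in $|x|/\rho$, with the following nodes.

| $\lvert x\rvert/\rho$ | $0$ | $1$ | $3/2$ | $12$ | $13$ |
|---|---|---|---|---|---|
| $\log\vartheta$ | $\lambda^9$ | $\lambda^9$ | $0$ | $0$ | $-\lambda^{100}$ |

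We define
$$\Theta_n(x)=\sum_{y\in\rho\mathbb Z^2}\vartheta(x-y)\int\widehat M_D\,\nu_y(dD),\qquad W_t=e^{-t}+\sum_{n\ge1}e^{-\max\{t,\lambda_n^{100}\}}\,\Theta_n .\tag{4.1}$$
The field $W_t$ is independent of $\xi_0$, and $W_t(x)$ depends only on the noises in $B(x,\frac12)$. The joint law of $(\xi,W_t)$ is invariant under the symmetries of $\mathbb Z^2$. Since $\Theta_n\le L_{91}$, we have $e^{-t}\le W_t\le e^{-t/2}$ for large $t$.

**Definition 4.1.** Let $R\ge10^4$. A function $T:\mathbb Z^2\to(0,10\log R]$ with finitely many values is *$R$-slow* if $|T(z)-T(z')|\le1$ whenever $|z-z'|\le\sqrt R$. Given a deterministic $W^0:\mathbb R^2\to[0,1]$, we write $Q_T$ for the form with $V=i(W^0+W_{T(z)})$ on $\square_z$.

**Theorem 4.2.** *There is $t_*$ such that the following holds. Let $t_*\le t_0\le T\le T'$, where $T$ and $T'$ are $R$-slow for some $R$. Let $\mathcal F$ be dominated by $\mathbf f$. Then*
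$$\mathbb EQ_{T'}(\mathbf f)+\mathcal D(\mathbf f)\le e^{1/t_0}\big(\mathbb EQ_T(\mathbf f)+\mathcal D(\mathbf f)\big),$$
$$\mathbb E\min_{\mathcal F}Q_{T'}\le\mathbb E\min_{\mathcal F}Q_T+\frac2{t_0}\big(\mathbb EQ_T(\mathbf f)+\mathcal D(\mathbf f)\big).$$

We interpolate with the $R$-slow functions $\min\{\max\{t,T\},T'\}$, $t\ge t_0$. Let $W$ be the corresponding absorption. It suffices to prove that for almost every $t$
$$\frac d{dt}\mathbb E\Psi\le t^{-2}\big(\mathbb EQ(\mathbf f)+\mathcal D(\mathbf f)\big).\tag{4.2}$$
Indeed, (4.2) for each single component of $\mathbf f$ gives the first claim, by Gronwall's lemma. Integrating (4.2) and letting $\gamma\to\infty$ then gives the second.

### 4.2 Local estimates

**Assumption (for this section).** We fix a large $t$, and the level $n$ for which $\lambda^{100}\le t<\lambda^{10000}$. Every fixed power of $t$ is then $o(L_1)$. We fix an *active* tile $z$, which means that $T(z)<t<T'(z)$. We write $U_j=B(z,j)$, and let $\ell\asymp t^{-8}$ be dyadic. On $U_{10}$,
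$$W\ge e^{-t-1}(1+\Theta_n).\tag{4.3}$$

Let $(e_j)$ be an orthonormal basis of $L^2(\mathbb R^2)$. Define the sources $b_j=1_{U_{20}^c}|\mathbf f-\mathbf f(z)|W^{1/2}e_j$ and the $\ell^2$-valued *wave* $\psi=(Gb_j)_j$. It solves the homogeneous equation in $U_{20}$. Set
$$\mathfrak e_z=\mathbb E\int_{U_{10}}W|\psi|^2,\qquad\mathfrak a_z=\sum_{z'}\frac{|\mathbf f(z')-\mathbf f(z)|^2}{(1+|z-z'|)^{10}} .$$
The triangle inequality and Lemma 2.10 give
$$\sum_z(\mathfrak e_z+\mathfrak a_z)\lesssim\mathbb EQ(\mathbf f)+\mathcal D(\mathbf f).\tag{4.4}$$

A *modification* in a set $U\subset U_{10}$ changes the potential by at most $t$ inside $U$ and keeps the absorption nonnegative. It does not change the sources. We write $\psi^P$ for the wave with the additional absorption $P$. We also set $m_U=\|\psi^{1_U}\|_U^2$, which is at most $\|\psi\|_U^2$ by (2.4).

Let $\mathbb E_D[\,\cdot\,]=\mathbb E[\widehat M_D\,\cdot\,]$. By the Cameron–Martin formula, this is the expectation after the shift $\xi_n\mapsto\xi_n+D$, with an indicator that is independent of $\xi_0$. For a design at $y$, the shift is a modification in $B(y,1)$. For $y\in U_9$, (4.3) gives
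$$\mathbb E\|\psi\|_{U_{10}}^2+\int\mathbb E_D\Big[\|\psi\|^2_{B(y,12\rho)}+L_9\|\psi\|^2_{B(y,\rho)}\Big]\nu_y(dD)\lesssim e^t\mathfrak e_z .\tag{4.5}$$

*Negligible events.* We claim that
$$\big(\mathbb E\|\psi\|_{U_{10}}^4\big)^{1/2}\le e^{Ct}\mathfrak a_z .$$
To see this, apply Lemma 2.7 to the sources at distance $j$ from $z$. For $j\le\sqrt R$, use $W\ge e^{-t-1}$ on $B(z,\sqrt R-1)$. For $j>\sqrt R$, the global bound $W\ge R^{-10}$ gives $R^Cj^{-20}$, while the local bound gives $e^{C'_{}t}R^{-C}$. Their geometric mean suffices.

Hence an event of probability at most $e^{-t^3}$ contributes at most $e^{-t^2}\mathfrak a_z$ to $\mathbb E\|\psi\|_{U_{10}}^2$. The same holds for $\mathbb E_D$, as $\widehat M_D\le e^t$. We call such events *negligible*, and write
$$X\preceq Y\qquad\text{for}\qquad X\le t^C\,Y+e^{-t^2/2}\mathfrak a_z .$$
Call the unshifted noise *regular* if all points of $U_{10}$ are $\ell$-tame. By Lemma 2.4, irregularity is negligible.

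When averaging along $1_U$ for a disc $U\subset U_8$, we cut $\mathbb R$ into *windows* of length $\kappa'\le t^{-2}$. Outside a negligible event, $s$ lies in a window on which $p$ varies by a bounded factor and which contains a regular configuration. We only consider such windows.

**Lemma 4.3.** *Let $0\le P\le1_U$ and $0<\kappa\le1$. Let $\mathcal J$ be a window and $s'\in\mathcal J$.*

*(a) One has*
$$\int_{\mathcal J}\|P^{1/2}\psi_s^{\kappa P}\|^2ds\lesssim\kappa'\Big(\|P^{1/2}\psi_{s'}\|^2+\frac{\kappa'}\kappa\|\psi_{s'}\|_U^2\Big).$$

*(b) After any modification in $U$, the integral in (a) is $\lesssim t^2\kappa^{-1}m_U(s')$, where $m_U$ refers to the unmodified system.*

*(c) Let $U'\subset U$ have distance at least $\rho$ from $\partial U$. After any modification in $U$,*
$$\big|\{s\in\mathcal J:\|1_{U'}G_s1_{U'}\|>\kappa'^{-2}\}\big|\le t^C\kappa'^2 .$$

*Proof.* Let $G'_s$ be the Green's function with the additional absorption $\kappa P$. Then
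$$\psi_s^{\kappa P}=(1+i\kappa G'_sP)\psi_{s'}+(s-s')G'_s1_U\psi_{s'} .$$
After multiplication by $P^{1/2}$, the first term has norm at most $2\|P^{1/2}\psi_{s'}\|$, by (2.3). For the second, Lemma 2.9(a) gives $\int\|P^{1/2}G'_sb\|^2ds\le\pi\|b\|^2/\kappa$. This proves (a).

For (b), use the resolvent identity in the same way, starting from $\psi^{1_U}_{s'}$. The potentials differ by $(s-s')1_U$ plus a fixed function on $U$ of size $O(t)$.

For (c), take a regular $s''\in\mathcal J$ and $\zeta=s''+i$. By (2.3) and (2.1), $\|1_{U'}G_\zeta1_U\|_2\lesssim\ell^{-1}$. Now apply Lemma 2.9(b). ∎

For $y\in\rho\mathbb Z^2$, let $\mathcal T_y$ be the event that $y$ is $\rho$-tame and that $|\langle\xi_n,1_X\rangle|\le1$ whenever $X$ is the barrier, the well or one of the grid squares of the designs at $y$. By Lemma 2.4 and Gaussian tails, $\mathbb P(\mathcal T_y^c)\le L_{10}^{-1}$. On $\mathcal T_y$, every design at $y$ satisfies $M_D\le L_{90}$ after the shift by $D$.

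**Lemma 4.4.** *If $B(y,2)\subset U\subset U_{10}$, then $\mathbb E[m_U;\mathcal T_y^c]\preceq L_{10}^{-1}e^t\mathfrak e_z$.*

*Proof.* Resample all the noises in $B(y,\frac12)$, and let $m'_U$ be the new value of $m_U$. It is independent of $\mathcal T_y$. The two systems agree outside $B(y,1)$. For a regular noise, Lemma 2.8(b) with $\tau=1$ gives $m_U\lesssim\ell^{-2}m'_U$. Finally $\mathbb Em'_U\lesssim e^t\mathfrak e_z$ by (4.5). ∎

The next lemma shows that the non-resonant intensity is small compared with the energy.

**Lemma 4.5.** *One has $\mathbb E\,m_{U_4}\preceq L_3^{-1}e^t\mathfrak e_z$.*

*Proof.* Cover $U_4$ by $O(\rho^{-2})$ discs $B(y,\rho)$ that meet it, with $y\in\rho\mathbb Z^2$. For each $y$, let $G^\circ$ and $\psi^\circ$ belong to the system in which all absorption is removed from $X=B(y,1)$.

Consider $G$, all the $G^\circ$, and all the $G^\circ$ with the barrier at $y$ added. Let $\mathcal G$ be the event that their compressions to $U_7$ have norm at most $L_3^2$. Average along $1_{U_8}$ with $\kappa'=L_3^{-1}$. By Lemma 4.3(c), $\mathcal G$ occupies at least half of each window. Apply Lemma 4.3(a) with $P=1_{U_4}$ and $\kappa=1$, and average over $s'$ in that half. With (4.5), this gives
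$$\mathbb E\,m_{U_4}\preceq\sum_y\mathbb E\big[\|\psi\|^2_{B(y,\rho)};\mathcal G\big]+L_3^{-1}e^t\mathfrak e_z .$$

On $\mathcal G$ the resolvent identity gives $\|\psi\|_{U_7}^2\lesssim L_3^4m_{U_7}$. By Lemma 4.4, the contribution of $\mathcal G\setminus\mathcal T_y$ is therefore $\preceq L_3^4L_{10}^{-1}e^t\mathfrak e_z$.

On $\mathcal G\cap\mathcal T_y$ we have $\|\psi-\psi^\circ\|_X^2\lesssim L_3^4\int_XW|\psi|^2$. Proposition 3.6, applied to each component of $\psi^\circ$, yields
$$\|\psi\|_{B(y,\rho)}^2\lesssim L_3^4\int_XW|\psi|^2+L_3^{-6}\|\psi\|_X^2+L_8\int_{\mathfrak D}\|\psi_D^\circ\|^2_{B(y,\rho)}\,\nu_y(dD).$$
Let $\psi_D$ and $W_D$ be the wave and the absorption after the shift by $D$. Removing $W_D$ from $X$ produces exactly the wave $\psi_D^\circ$. Hence for $D\in\mathfrak D$
$$\|\psi^\circ_D\|^2_{B(y,\rho)}\lesssim\|\psi_D\|_{B(y,\rho)}^2+L_{12}^2\int_XW_D|\psi_D|^2 .$$
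On $\mathcal T_y$ the truncation in $\widehat M_D$ is inactive. So the expectation of the right-hand side on $\mathcal T_y$ is bounded by the corresponding $\mathbb E_D$-expectation. By (4.5) and $\widehat M_D\le L_{90}$, the contribution of $\mathcal G\cap\mathcal T_y$ is at most a constant times
$$\big(L_3^4+L_3^{-6}e^t+L_8L_9^{-1}e^t+L_8L_{12}^2L_{90}\big)\mathfrak e_z .$$
Since $e^t\ge L_{100}$, the lemma follows. ∎

Inside the wells the absorption carries the large weight $L_9$, so a stronger bound is needed there.

**Lemma 4.6.** *Let $y\in U_1\cap\rho\mathbb Z^2$, let $0\le P\le1_z$ be independent of $\xi_0$, and let $J=\|P^{1/2}\psi^{\kappa P}\|^2$ with $\kappa=L_2^{-1}$.*

*(a) $\mathbb EJ+\mathbb E_DJ\preceq L_2L_3^{-1}e^t\mathfrak e_z$ for every design $D$ at $y$.*

*(b) If $P$ is supported in $B(y,2\rho)$, then $\int\mathbb E_DJ\,\nu_y(dD)\preceq L_2L_{10}^{-1}e^t\mathfrak e_z$.*

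*Proof.* Part (a) follows from Lemma 4.3(b), with $U=U_4$ and $\kappa'=t^{-2}$, and Lemma 4.5.

For (b), let $\mathcal N$ be the event that, for the unshifted noise, $y$ is $\rho$-tame for none of the operators $\mathcal H+s$ with $|s|\le1$.

On $\mathcal N$, average along $1_{U_4}$ as in (a). A window that meets $\mathcal N$ lies in $\mathcal T_y^c$. The contribution is therefore $\preceq L_2\,\mathbb E[m_{U_4};\mathcal T_y^c]$, and Lemma 4.4 applies.

On $\mathcal N^c$, average along $1_U$ with $U=B(y,12\rho)$ and $\kappa'=L_{10}^{-1}$. Throughout a window that meets $\mathcal N^c$, the shifted system is of the form in Lemma 3.4. By that lemma and Lemma 4.3(c), at least half of the $s'$ in the window satisfy
$$\|\psi_{s'}\|_{B(y,2\rho)}\lesssim e^{-c\lambda^{11}}\rho^{-2}L_{10}^2\|\psi_{s'}\|_U .$$
By Lemma 4.3(a), the contribution is $\preceq L_2L_{10}^{-1}\mathbb E_D\|\psi\|_U^2$. Now use (4.5). ∎

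### 4.3 Proof of Theorem 4.2

The rate $\omega=-\partial_tW$ vanishes off the active tiles. On an active tile,
$$0\le\omega\le e^{-t}(L_1+\Theta_n)\le e^{-t/2},\tag{4.6}$$
because the levels above $n$ are constant in time and $1+\sum_{m<n}\Theta_m\le L_1$.

Partition each active tile into dyadic squares $B$ of side $r\asymp L_2^{-1}$. Write $\omega1_B=\omega_BP_B$, where $\omega_B=\sup_B\omega$. The function $\log\vartheta$ is $t^2$-Lipschitz on the support of $\vartheta$, and equals $-\lambda^{100}$ at its edge. Hence $\Theta_n(x)\le2\Theta_n(x')+1$ for $|x-x'|\le10\ell$. With (4.3), this gives
$$\omega_B\lesssim L_1W(x)\qquad\text{whenever }\operatorname{dist}(x,B)\le5\ell .\tag{4.7}$$

Each $Q(f)$ is a finite linear combination of squared Hilbert–Schmidt norms of operators $(S-1)1_z$ and $1_{z'}(S-1)1_z$. By Lemma 2.7 we may differentiate under the expectation, which gives
$$\frac d{dt}\mathbb E\Psi=-\sum_B\mathbb E\big[\omega_B\,\partial_{\eta}\Psi\big].$$
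Here $\partial_\eta$ is the derivative for the additional absorption $\eta P_B$.

Average each term along $P_B$, and apply Lemma 3.2 with $\kappa=L_2^{-1}$ and $w=e^{-t-1}$. Outside a negligible event, $|p'|\le p$. Use also
$$t\sqrt{II^\perp}\le L_1^{-2}I+t^2L_1^2I^\perp .$$
We now bound the sum over $B\subset\square_z$ for an active $z$.

*Nearby sources.* Split $\Gamma_\zeta$ into $1_{U_{20}}\Gamma_\zeta$ and $1_{U_{20}^c}\Gamma_\zeta$. By (2.4), (4.6) and Lemma 2.10, the first part contributes at most $Ct^2L_1^2e^{-t/2}\mathfrak a_z$ to all terms together. The second part has the kernel $P_B^{1/2}\psi$.

*The terms $I$ and $I^\perp$.* Let the noise be regular. On each dyadic square of side $\ell$ write $\psi=\varphi u$. Replacing $u$ by its mean on $B$ gives a kernel of rank one. By Poincaré's inequality, $I^\perp\lesssim r^2\|\nabla u\|_B^2$. By (2.1) and (4.7), these terms contribute
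$$\preceq L_1\big(\kappa+L_1^{-2}+L_1^2r^2\big)\mathfrak e_z .$$

*The term $I(s+i\kappa)$.* This is the quantity $J$ of Lemma 4.6. Expand $\omega_B$ by (4.6) and (4.1). The weight $\sup_B\vartheta(\cdot-y)$ is at most $L_9$, and it is at most $1$ unless $B\subset B(y,2\rho)$. There are $r^{-2}$ squares, so these terms contribute
$$\preceq r^{-2}\big(L_1L_2L_3^{-1}+L_9L_2L_{10}^{-1}\big)\mathfrak e_z .$$

The total is at most $t^CL_1^{-1}(\mathfrak e_z+\mathfrak a_z)$. Summing over $z$ with (4.4) proves (4.2). ∎

## 5 The conductivity vanishes

In this section $E$ is fixed, and constants may depend on it.

### 5.1 Existence of the limit

**Definition 5.1.** Let $k_t$ be the function $k$ of Definition 3.1 for $V=iW_t$. The *conductivity* is
$$d(t)=\tfrac12\sum_zz_1^2\,\mathbb Ek_t(0,z).$$
By Lemma 2.7, $\sum_z|z|^3\,\mathbb Ek_t(0,z)\le e^{Ct}$.

**Lemma 5.2.** *Fix $t\ge t_*$. Let $R\to\infty$, $E_R\to E$ and $\tau_R\to0$. Let $k$ and $Q$ belong to the energy $E_R$ and to $V=iW^R$, where $W^R\le3$ and $\inf W^R>0$.*

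*(a) If $|W^R-W_t|\le\tau_R$ everywhere, then $\mathbb EQ(f(\cdot/R))\to d(t)\int|\nabla f|^2$ for every compactly supported, piecewise smooth Lipschitz function $f$.*

*(b) If $|W^R-W_t|\le\tau_R$ on $B(0,0.9R)$, then in probability*
$$\frac1{2R^2}\sum_{|z|,|z'|\le R/2}(z_1-z_1')^2k(z,z')\to\frac\pi4d(t).$$

*Proof.* By Lemma 2.7, the pairs with $|z-z'|>j$ contribute $O(1/j)$ in mean, uniformly in $R$.

For the other pairs, apply (2.2) to $G1_zg$ and $G_t1_{z'}g'$, where $G_t$ belongs to $E$ and $W_t$. Use a cutoff of slope $O(1/R)$ supported in $B(z,R/4)$. By Lemmas 2.4 and 2.7, all moments of $\|1_{z'}(G-G_t)1_z\|_2$ tend to zero, uniformly in $z$. We may thus replace $k$ by $k_t$.

Now (a) follows from the lattice symmetries, and (b) from the ergodic theorem. ∎

By Lemma 5.2(a) and Theorem 4.2,
$$d(t')+1\le e^{1/t}(d(t)+1)\qquad\text{for }t'\ge t\ge t_* .$$
Hence $d$ is bounded on $[t_*,\infty)$ and has a limit $d_\infty$.

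**Theorem 5.3.** *One has $d_\infty=0$.*

### 5.2 Affine functions are almost harmonic

Fix a large integer $K$ and $t_0\ge t_*$, and let the integer $R$ tend to infinity. Set $t_1=10\log R$ and $N=R^{C_0}$, with $C_0$ a large integer. Let
$$F(z)=(N-|z|_\infty/R)_+ .$$
This function is affine in four sectors. By the third moment bound in Definition 5.1, for $W^0=0$,
$$\mathbb EQ_t(F)=4N^2\big(d(t)+o(1)\big)\qquad\text{for }t\in\{t_0,t_1\}.\tag{5.1}$$

Let $x_j$ be the points of $8K^3R\,\mathbb Z^2$ for which $B(x_j,4K^3R)$ lies in the sector where $F=N+z_1/R$. Their number is of order $N^2/K^6$. Near $x_j$, use the coordinate $x=(z-x_j)/R$.

Let $T=t_1$ for $2\le|x|\le K^3$. Let $T=t_0$ for $|x|\le1$, and outside all the discs $|x|\le K^3+1$. Interpolate linearly in $|x|$. Then $T$ is $R$-slow. Each $x_j$ is the centre of an absorbing island, surrounded by a wide annulus in which the absorption is at most $R^{-5}$.

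Let $g_j$ be $x_1$ times a cutoff that passes from $1$ to $0$ between $|x|=2$ and $|x|=3$. Let $F_j$ be $x_1$ times a cutoff between $|x|=2K^3$ and $|x|=3K^3$.

**Lemma 5.4.** *Let $W^0=0$. One can choose $j=j(R)$ so that*
$$\limsup_{R\to\infty}\mathbb E|Q_T(F_j,g_j)|\lesssim K^6\sqrt\delta,\qquad\text{where }\delta=|d(t_0)-d_\infty|+1/t_0 .$$

*Proof.* For $\alpha\in(0,1]$ let $\mathcal F=\{F+\sum_j\pm\alpha g_j\}$. The $g_j$ have disjoint supports. Hence $\mathcal F$ is dominated by $\mathbf f=\sqrt3\,(F,(g_j)_j)$, and $Q(\sum\pm g_j)\le2\sum Q(g_j)$.

By Theorem 4.2, applied from $t_0$ to $T$, we have $\mathbb EQ_T(g_j)\lesssim1$ and $\mathbb EQ_T(\mathbf f)+\mathcal D(\mathbf f)\lesssim N^2$. Choose the sign of $g_j$ opposite to that of $Q_T(F,g_j)$. The same theorem and (5.1) then give
$$\mathbb E\min_{\mathcal F}Q_T\le4N^2\big(d_\infty+C\delta+C\alpha^2+o(1)\big)-2\alpha\sum_j\mathbb E|Q_T(F,g_j)| .$$
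On the other hand, $\mathbb EQ_{t_1}(g_j)\lesssim R^{-3}$ by Lemma 2.10. Theorem 4.2, applied from $T$ to $t_1$, and (5.1) give
$$\mathbb E\min_{\mathcal F}Q_T\ge\mathbb E\min_{\mathcal F}Q_{t_1}-CN^2/t_0\ge4N^2\big(d_\infty-C\delta-o(1)\big).$$
Take $\alpha\asymp\sqrt\delta$. For some $j$ we obtain the claimed bound for $Q_T(F,g_j)$.

The difference $Q_T(F,g_j)-Q_T(F_j,g_j)$ only involves transmissions from $\{|x|\le3\}$ to $\{|x|\ge2K^3\}$, with coefficients $O(N)$. These cross a shell of width at least $R$ on which $W\ge e^{-t_0}$. Apply Lemma 2.8(a) in the middle of that shell, and then Lemma 2.7. The mean transmission is smaller than every power of $1/R$. ∎

### 5.3 Proof of Theorem 5.3

Suppose that $d_\infty>0$. Take $j$ from Lemma 5.4, and write $f=F_j$ and $g=g_j$. Let $W$ be the absorption belonging to $T$. Put $\mathcal C=\{K<|x|<2K\}$ and $\tau=K^3/R$. For $\operatorname{Im}\zeta\ge0$ set
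$$G_\zeta=(\mathcal H-E-iW-\zeta1_{\mathcal C})^{-1},\qquad S_\zeta=1+2iW^{1/2}G_\zeta W^{1/2},$$
$$\Phi(\zeta)=\tfrac12\operatorname{tr}\big([f,S_\zeta][S_\zeta^{-1},g]\big),\qquad\beta(\zeta)=\det(S_\zeta S_0^*).$$
For real $s$ the operator $S_s$ is unitary. Then $|\beta(s)|=1$, and $\Phi(s)$ is $Q_T(f,g)$ for the noise $\xi-s1_{\mathcal C}$.

*Step 1: the submean inequality.* The operator $S_\zeta S_0^*$ is a contraction and differs from $1$ by a trace class operator. Hence $\beta(\zeta)S_\zeta^{-1}$ extends analytically across the zeros of $\beta$, with norm at most $1$.

Since $[S^{-1},g]=S^{-1}[g,S]S^{-1}$, the function $\beta^2\Phi$ is analytic on the closed upper half-plane. It grows at most polynomially, by the resolvent identity and $\inf W>0$. Let $\mu$ be the harmonic measure of $\mathbb R$ seen from $i\tau$. Then
$$|\beta(i\tau)|\,|\Phi(i\tau)|^{1/2}\le\int|\Phi(s)|^{1/2}\mu(ds).\tag{5.2}$$

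*Step 2: the value at $i\tau$.* Write $S=S_{i\tau}$ and
$$\epsilon=\operatorname{tr}(1-SS^*)=4\tau\|W^{1/2}G_{i\tau}1_{\mathcal C}\|_2^2 .$$
Let $\mathcal A$, $\mathcal M$ and $\mathcal O$ be the unions of the tiles with $|x|\le2$, with $2<|x|<K^3$ and with $|x|\ge K^3$. As $W\le R^{-5}$ on $\mathcal M$, Lemma 2.10 shows that all transmissions from $\mathcal M$ have total mean $o(1)$.

Let $Q'$ be the form $Q_T$ with $W^0=\tau1_{\mathcal C}$. For each fixed function $h$ of $x$ as in Lemma 5.2(a), that lemma and Theorem 4.2 give
$$\limsup_{R\to\infty}\mathbb EQ'(h)\lesssim\int|\nabla h|^2,\tag{5.3}$$
with a constant independent of $t_0$ and $K$. Choose $h=1$ near $\mathcal C$ and $h=0$ near $\mathcal A\cup\mathcal O$, interpolating linearly in $\log|x|$. In two dimensions $\int|\nabla h|^2\lesssim1/\log K$. Therefore
$$\limsup_{R\to\infty}\mathbb E\epsilon\lesssim1/\log K .$$

Apply Lemmas 2.6 and 2.8(a) inside $\mathcal C$, with $\ell=\ell_0$. With probability $1-o(1)$ we get $\|1_{\mathcal O}S1_{\mathcal A}\|_2\lesssim\epsilon/(\tau R)$. Thus, with $o(1)$ understood in probability,
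$$S=1_{\mathcal A}S1_{\mathcal A}+1_{\mathcal M}+1_{\mathcal O}S1_{\mathcal O}+S',\qquad\|S'\|_2\lesssim K^{-3}\epsilon+o(1).$$

We have $f=g=x_1$ on $\mathcal A$ and $g=0$ on $\mathcal O$. Also $|f|\lesssim K^3$ and $|g|\lesssim1$. By Lemma 5.2(b),
$$\tfrac12\operatorname{tr}\big([f,S][S^*,g]\big)\ge\tfrac\pi4d(t_0)-C\epsilon^2-o(1),\qquad\big\|[g,[f,S]]\big\|\lesssim1+\epsilon+o(1).$$
If $\epsilon\le\frac12$, then $\|S^{-1}-S^*\|_1\le2\epsilon$ and $|\beta(i\tau)|^2\ge1-\epsilon$. Moreover,
$$\Phi(i\tau)=\tfrac12\operatorname{tr}\big([f,S][S^*,g]\big)+\tfrac12\operatorname{tr}\big((S^{-1}-S^*)[g,[f,S]]\big).$$
We can therefore fix $K$ so that, for all large $t_0$, the left-hand side of (5.2) satisfies
$$\liminf_{R\to\infty}\mathbb E\big[|\beta(i\tau)|\,|\Phi(i\tau)|^{1/2}\big]\ge\tfrac14\sqrt{d_\infty}.\tag{5.4}$$

*Step 3: the boundary values.* The function $S_\zeta$ is bounded and analytic, with unitary boundary values. Parseval's identity gives $\int\|S_s-S\|_2^2\,\mu(ds)=\epsilon$. Together with (5.3) for $f$ and $g$, this yields
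$$\limsup_{R\to\infty}\mathbb E\int|\Phi|\,d\mu\lesssim K^6 .$$
By the Cauchy–Schwarz inequality, the range $|s|>M\tau$ contributes at most $CK^3M^{-1/2}$ to the mean of the right-hand side of (5.2).

For $|s|\le M\tau$, the $L^2$-norm of $s1_{\mathcal C}$ is at most $CMK^4$, uniformly in $R$. The Cameron–Martin formula for $\xi_0$ gives
$$\mathbb E|\Phi(s)|^{1/2}\le e^{CM^2K^8}\big(\mathbb E|Q_T(f,g)|\big)^{1/2}.$$
Choose first $M$ and then $t_0$ large. By Lemma 5.4, the mean of the right-hand side of (5.2) becomes arbitrarily small for large $R$. This contradicts (5.4). ∎

## 6 Localization

### 6.1 Exponential decay of the transmission

In this section the absorption is deterministic, and $V=iW$ with $\inf W>0$. Write
$$\mathfrak t(X,Y)=\|W^{1/2}1_YG1_XW^{1/2}\|_2 .$$

**Definition 6.1.** Fix $E_0$ and $\tau_0\in(0,\frac12]$. Let $a(R)$ be the supremum of $\mathbb E\,\mathfrak t(X,Y)^{1/2}$ over

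- energies with $|E-E_0|\le\tau_0$,
- absorptions $W\le\tau_0+R^{-1/4}$,
- sets with $\operatorname{diam}X\le R$ and $\operatorname{dist}(X,Y)\ge R$.

**Lemma 6.2.** *One has $a(R)\to0$ as $(\tau_0,R)\to(0,\infty)$.*

*Proof.* By covering $X$ with boundedly many smaller discs, it suffices to show that $\mathbb EQ(f(\cdot/R))\to0$ for one fixed smooth bump function $f$.

Apply Theorem 4.2 with $W^0=W$ and constants $T=t$, $T'=t'$. Let $t'\to\infty$ and use Fatou's lemma. By Lemma 5.2(a), along any admissible sequence,
$$\limsup\mathbb EQ(f(\cdot/R))\le\big(e^{1/t}(d(t)+1)-1\big)\int|\nabla f|^2 ,$$
where $d$ is taken at $E_0$. The right-hand side tends to zero as $t\to\infty$, by Theorem 5.3. ∎

**Lemma 6.3.** *For large $R$ and $\sqrt R\le w\le R$, with constants independent of $\tau_0$,*
$$a(2R+w)\le C(R/w)^Ca(R)^2+e^{-cR}.$$

*Proof.* Let $X$, $Y$ and $W$ be admissible at scale $2R+w$. Put
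$$\mathcal C=\{R<\operatorname{dist}(\cdot,X)<R+w\},\qquad\tau=|\mathcal C|^{-1/2}.$$
Then $1/R\lesssim\tau\lesssim1/w$, so $W+\tau1_{\mathcal C}$ is admissible at scale $R$. Let $G'$ and $\mathfrak t'$ belong to this absorption, and let
$$\alpha_X=\sqrt\tau\,\|1_{\mathcal C}G'1_XW^{1/2}\|_2,\qquad\alpha_Y=\sqrt\tau\,\|1_{\mathcal C}G'1_YW^{1/2}\|_2 .$$

Average along $1_{\mathcal C}$, for which $s$ has variance $\tau^2/2$. Use Lemma 2.9(b) with $\zeta=s'+i\tau$, and then integrate over $|s'|\le\tau$ against $p$. This gives
$$\mathbb E\,\mathfrak t(X,Y)^{1/2}\lesssim\mathbb E\big(\mathfrak t'(X,Y)+\alpha_X\alpha_Y\big)^{1/2}.$$

Take $\ell=\ell_0(w/R)^2$. By Lemma 2.6, outside an event of probability $CR^2e^{-cR}$ there are cutoffs of slope $O(1/w)$ within the inner third and within the outer third of $\mathcal C$. By Lemma 2.10 and the Cauchy–Schwarz inequality, the exceptional event contributes at most $e^{-c'R}$. Off that event, Lemma 2.8(a) gives
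$$\mathfrak t'(X,Y)\lesssim(R/w)^C\alpha_X\alpha_Y .$$

Let $\tilde\alpha_X$ be $\alpha_X$ after resampling the noise where $\operatorname{dist}(\cdot,X)>R+w/2$. Let $\tilde\alpha_Y$ be $\alpha_Y$ after independently resampling it on the complement. These two variables are independent. Off the exceptional event, Lemma 2.8(b) gives
$$\alpha_X\lesssim(R/w)^C\tilde\alpha_X,\qquad\alpha_Y\lesssim(R/w)^C\tilde\alpha_Y .$$
Finally, $\mathcal C$ is a union of boundedly many sets of diameter at most $R$, each at distance at least $R$ from $X$ and from $Y$. Hence $\mathbb E\tilde\alpha_X^{1/2}$ and $\mathbb E\tilde\alpha_Y^{1/2}$ are both $\lesssim a(R)$. ∎

**Proposition 6.4.** *For every $E_0$ there are $\tau_0,C,c>0$ such that*
$$\mathbb E\,\mathfrak t\big(B(z,2),B(z',2)\big)^{1/2}\le Ce^{-c|z-z'|}$$
*whenever $|E-E_0|\le\tau_0$ and $W\le\tau_0$.*

*Proof.* Let $R_{n+1}=(2+n^{-2})R_n$, so that $R_n\asymp2^nR_1$. For large $R_1$, Lemma 6.3 gives
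$$a(R_{n+1})\le C_1n^{C_1}a(R_n)^2+e^{-cR_n}.$$
The numbers $b_n=2C_1(n+1)^{C_1}a(R_n)$ then satisfy
$$b_{n+1}\le\tfrac12b_n^2+\tfrac12\exp(-2^{n+1}).$$
By Lemma 6.2 we can choose $\tau_0$ and $R_1$ so that $b_1\le e^{-2}$. Induction gives $b_n\le\exp(-2^n)$, which proves the claim for large $|z-z'|$. Bounded distances are covered by Lemma 2.10. ∎

### 6.2 Proof of Theorem 1.1

Let $G=(\mathcal H-E-i\eta)^{-1}$. We first show that, for $|E-E_0|\le\tau_0$ and $0<\eta\le\tau:=\tau_0/2$,
$$\eta\,\mathbb E\|1_zG1_{z'}\|_2^2\le Ce^{-c|z-z'|}.\tag{6.1}$$
Constants may now depend on $E_0$. By Lemma 2.10 we may assume that $U=B(z,2)$ and $U'=B(z',2)$ are disjoint. Let $G'$ have the absorption $\eta+\tau1_U$, and let $G''$ have the absorption $\eta+\tau1_U+\tau1_{U'}$.

Average along $1_{U'}$ with Lemma 2.9(b), as in the proof of Lemma 6.3. This gives
$$\mathbb E\|1_UG'1_{z'}\|_2^{1/4}\lesssim\mathbb E\Big[\|1_UG''1_{U'}\|_2^{1/4}\big(1+\|1_{U'}G''1_{z'}\|_2\big)^{1/4}\Big]\lesssim e^{-c|z-z'|},$$
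by Proposition 6.4, Lemma 2.7 and the Cauchy–Schwarz inequality.

Next, average along $1_U$ and use (2.5) with $\zeta=s'+i\tau$, $|s'|\le1$. We obtain two bounds for the conditional mean of $\eta\|1_zG1_{z'}\|_2^2$.

- With sources in $\square_{z'}$, it is at most $C\|1_UG'1_{z'}\|_2^2$.
- With sources in $\square_z$, it is at most $C\|(\eta+\tau1_U)^{1/2}G'1_z\|_2^2$. This has bounded moments by Lemma 2.7.

Take the geometric mean with weights $\frac1{16}$ and $\frac{15}{16}$, integrate over $s'$, and apply the Cauchy–Schwarz inequality. This proves (6.1).

Let $\mathbb I'$ be a bounded open interval containing $\mathbb I$. By compactness, (6.1) holds uniformly on $\mathbb I'$ for small $\eta$. For continuous $\phi$ with $|\phi|\le1_{\mathbb I'}$,
$$\phi(\mathcal H)=\lim_{\eta\downarrow0}\frac\eta\pi\int\phi(E)\,GG^*\,dE .$$
Hence, along $\eta=1/n$,
$$\|1_z\phi(\mathcal H)1_{z'}\|_1\le\liminf_{\eta\downarrow0}\frac\eta\pi\int_{\mathbb I'}\sum_y\|1_zG1_y\|_2\|1_{z'}G1_y\|_2\,dE .$$
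The right-hand side does not depend on $\phi$. The bound is preserved under bounded pointwise limits of $\phi$, so it holds for all Borel functions with $|\phi|\le1_{\mathbb I}$.

By Fatou's lemma, the Cauchy–Schwarz inequality and (6.1), the right-hand side has mean at most
$$C\sum_ye^{-c(|z-y|+|y-z'|)/2}\lesssim e^{-c|z-z'|/4}.\qquad∎$$
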